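\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
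\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Maximality of local Galois actions]{Maximality of local Galois actions for abelian and hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$ whose algebraic monodromy groups $\bG_p$ are connected. We bound from below the image in $\bG_p$ of the decomposition group at a single place $v$ above $p$. For every $v$ in an explicit set of density one, we prove that a local subrepresentation of an irreducible representation of $\bG_p$ never has larger average Hodge--Tate weight than the whole. This extends the local indecomposability theorem of Hida and Zhao from rank two to every rank, provided the two Hodge numbers are coprime. If $v$ is also ordinary, we show that the local monodromy is as large as possible in each simple factor of ball type, and that local Tate classes of every codimension are global when all factors are unitary of coprime signature. We give applications to $H^2$ of hyperk\"ahler varieties. The proof is a transcendence argument in the $p$-adic tube of an abelian subvariety which exists only modulo $v$.
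\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Local maximality conjecture}\label{s1.1}
Consider an elliptic curve without complex multiplication over a number field $K$, and a place $v\mid p$ of good ordinary reduction. Serre showed that the decomposition group $\Gal_{K_v}$ has open image in a Borel subgroup of $\GL_2(\Q_p)$ \cite[IV, A.2.4]{Se68}. This is the local companion of his open image theorem.

The global theorem has been widely generalized. Larsen \cite{La95} conjectured that the Galois image on the $\ell$-adic cohomology of any smooth proper variety is maximal, in a suitable sense, for all large $\ell$. For abelian varieties this is due to Wintenberger \cite{Wi02}. Hui and Larsen \cite{HL20} reduced the conjecture to a comparison of commutants, which gave a new proof for abelian varieties and settled the case of $H^2$ of hyperk\"ahler varieties. Tang and Zou \cite{TZ26} extended the latter result to all degrees. These theorems concern the group generated by all decomposition groups. They give no lower bound for any one of them, and such a bound is the subject of this paper.

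Let $A/K$ be an abelian variety, let $V_p:=H^1(A_{\overline K},\Qb_p)$, and let $\bG_p\subset\GL(V_p)$ be the Zariski closure of the image of $\Gal_K$. It is reductive by \cite{Fa83}. After a finite extension of $K$, it is connected for all $p$, and \emph{we assume this throughout}. An irreducible $\Gal_K$-subrepresentation of $V_p$ will be called a \emph{constituent}. For a place $v\mid p$ of good reduction, let $\bH_v\subset\bG_p$ be the Zariski closure of the image of $\Gal_{K_v}$.

We call $v$ \emph{generic} if the Frobenius eigenvalues of $A$ at $v$ generate a torsion-free group of rank equal to $\rank\bG_p$. Generic places have density one. Suppose that $v$ is generic and ordinary. Then $\bH_v$ contains a maximal torus $\bT$ of $\bG_p$, and inertia acts on the semisimplification of $V_p$ through the cyclotomic character followed by a cocharacter $\mu$ of $\bT$. Let $R_v$ be the set of roots $\alpha$ of $\bG_p$ with $\langle\alpha,\mu\rangle=1$, and let $\bU_\alpha$ denote the root groups. By Lemma~\ref{shape},
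\begin{equation}\label{eq:shape}
\bH_v=\bT\ltimes\prod_{\alpha\in S_v}\bU_\alpha\qquad\text{for a subset }S_v\subset R_v.
\end{equation}
One may think of $S_v$ as the set of non-trivial Serre--Tate coordinates of $A$ in a Frobenius eigenbasis. The natural extension of Serre's local theorem is the following.

\begin{conj}\label{conj}
If $v$ is generic and ordinary, then $S_v=R_v$.
\end{conj}

For an elliptic curve, $S_v=\emptyset$ forces a multiple of Frobenius to lift to characteristic zero. In higher dimension the vanishing of some of the coordinates produces at best a $p$-adic combination of endomorphisms which lifts, and this has no evident global meaning. Indeed, over a $p$-adic field the Serre--Tate coordinates can be prescribed freely, so a proof must use that $A$ is defined over $\Qb$.

When the constituents have dimension two, Conjecture~\ref{conj} is the weight two case of the question of Greenberg and Coleman on local indecomposability (see \cite[Question~1]{GV04}). It was solved by Hida \cite{Hi13} when $p$ is unramified in the relevant fields, and by Zhao \cite{Zh14} without that assumption. These are the closest precedents of our results. In higher rank there is work on Hida families of Siegel modular forms \cite{DP26}, but we know of no comparable theorem for individual abelian varieties.

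\subsection{Main results of the paper}
Let $N$ be a crystalline $\Qb_p$-representation of $\Gal_{K_v}$ and let $\tau\colon K_v\to\Qb_p$ be a continuous embedding. We write $\deg_\tau N$ for the sum of the $\tau$-Hodge--Tate weights of $N$, normalized so that $V_p$ has weights $0$ and $1$. A place $v\mid p$ of good reduction is \emph{regular} if the crystalline Frobenius has distinct eigenvalues on each constituent. Every generic place is regular (Lemma~\ref{generic}). Our main theorem needs neither ordinary reduction nor any condition on ramification.

\begin{thm}\label{main}
Let $v\mid p$ be a regular place and $N$ an irreducible algebraic representation of $\bG_p$. For every non-zero $\Gal_{K_v}$-subrepresentation $N'\subset N$ and every $\tau$,
$$\frac{\deg_\tau N'}{\dim N'}\le\frac{\deg_\tau N}{\dim N}.$$
\end{thm}

\begin{cor}\label{cor}
Let $v\mid p$ be a regular place.
\begin{enumerate}[(a)]
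\item If $N$ is an irreducible representation of $\bG_p$ and $\deg_\tau N$ is prime to $\dim N$ for some $\tau$, then $N$ is indecomposable under $\Gal_{K_v}$.
\item The vectors in the rational $p$-adic Tate module of $A$ which are fixed by inertia at $v$ form a $\Gal_K$-stable subspace. If $A$ has no simple factor of Albert type IV, this subspace is zero; that is, $A(K_v^{\mathrm{nr}})[p^\infty]$ is finite.
\end{enumerate}
\end{cor}

Let $v$ now be generic and ordinary. A simple factor of $\bG_p$ of type $A_{a+b-1}$ has \emph{signature} $(a,b)$ if its roots in $R_v$ are, in suitable standard coordinates, the $e_i-e_j$ with $i\le a<j$. It is of \emph{ball type} if $\min(a,b)=1$.

\begin{thm}\label{main2}
Let $v$ be generic and ordinary.
\begin{enumerate}[(a)]
\item The sum of the roots in $R_v$ is a linear combination of the roots in $S_v$ with non-negative coefficients.
\item The set $S_v$ contains every root of $R_v$ which belongs to a factor of ball type. In particular, Conjecture~\ref{conj} holds if all simple factors of $\bG_p$ have type $A_1$ or $A_2$, or if in each constituent one of the two Hodge--Tate weights has multiplicity at most one.
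\item If every simple factor of $\bG_p$ has type $A$ and signature $(a,b)$ with $\gcd(a,b)=1$, then for all $n$ and $i$,
$$H^{2i}(A^n_{\overline K},\Q_p(i))^{\Gal_{K_v}}=H^{2i}(A^n_{\overline K},\Q_p(i))^{\Gal_K}.$$
\item If $\bG_p=\GSp_{2g}$, where $g=\dim A$, then the image of inertia at $v$ contains a unipotent element $\gamma$ with $\rank(\gamma-1)=g$.
\end{enumerate}
\end{thm}

Part (b) covers abelian varieties of $\GL_2$-type, Mumford's fourfolds, Jacobians of Picard curves, and all abelian varieties on which an imaginary quadratic field acts with signature $(1,n)$. Part (c) is a local Tate conjecture in every codimension. For varieties that are only defined over a $p$-adic field, such statements fail already for divisors; see \cite{GL19}.

Next let $X/K$ be a hyperk\"ahler variety with $b_2>3$, for instance a K3 surface. Let $\Lambda\subset H^2(X_\C,\Q(1))$ be the transcendental part. Its endomorphism algebra $E$ is a totally real field or a CM field \cite{Za83}. We enlarge $K$ so that a Kuga--Satake variety $A$ is defined over $K$ and is related to $X$ as in \S\ref{s4.4}. Then $\Lambda\otimes\Qb_p$ is a representation of $\bG_p$.

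\begin{thm}\label{main3}
Let $v\mid p$ be generic and ordinary for $A$.
\begin{enumerate}[(a)]
\item If $E$ is a CM field, then the local monodromy of $X$ is maximal: $\bH_v$ and $\bT\ltimes\prod_{\alpha\in R_v}\bU_\alpha$ have the same image in $\GL(\Lambda\otimes\Qb_p)$. The unipotent radical of this image has dimension $\dim_E\Lambda-1$.
\item If $E$ is totally real, then some element of inertia at $v$ acts unipotently on $H^2(X_{\overline K},\Q_p)$ with a Jordan block of size three.
\end{enumerate}
\end{thm}

\begin{remark}
We do not prove Larsen's conjecture for any new variety, and we do not prove Conjecture~\ref{conj} beyond ball type. For example, Theorem~\ref{main} does not exclude a local splitting of a constituent into two summands with the same average weight. The regularity hypothesis cannot simply be omitted. Suppose that $K_v=\Q_p$, that $v$ is ordinary, and that a constituent $W$ of degree one has a repeated Frobenius eigenvalue. Then the Hodge line generates a proper Frobenius-stable subspace, and $W$ splits locally.
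\end{remark}

\subsection{Ingredients and structure of the paper}
Everything is deduced from a statement in which no Galois group appears. If an abelian variety $B/K$ has good reduction $B_k$ at $v$, then $\End(B_k)$ acts on $H^1_{\dR}(B/K)\otimes K_v$ through crystalline cohomology.

\begin{thm}\label{key}
Let $B$ be an abelian variety over a number field $K$ with good reduction $B_k$ at $v$. Let $H:=H^1_{\dR}(B/K)$ and let $U$ be a $K$-subspace of $H^0(B,\Omega^1)\subset H$. Suppose that the inequality
\begin{equation}\label{ineq}
\dim(U\cap\phi^*H)\le\frac{\dim U}{\dim H}\cdot\dim\phi^*H
\end{equation}
holds over $\overline K$ for every $\phi\in\End(B_{\overline K})$. Then it holds over $K_v$ for every $\phi\in\End(B_k)$.
\end{thm}

Here is the argument in the first interesting case. Let $A$ be an abelian surface whose endomorphism ring is the ring of integers of a real quadratic field $F$. Suppose that its Frobenius $\pi$ at an ordinary place $v$ generates a quartic field $F'$, and that one of the two constituents splits locally. Put $B:=A\otimes_{\cO_F}\cO_{F'}$, an abelian fourfold. The kernel of $\pi\otimes1-1\otimes\pi$ contains an abelian surface $C\subset B_k$, which does not lift. The splitting provides an invariant $1$-form $\omega$ on $B$, defined over $\Qb$, whose crystalline class vanishes on $C$. Hence $\omega$ has a primitive on a whole $p$-adic tube around $C$. The zero locus of the primitive is an analytic threefold with two proper directions and only one open direction.

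Forcing a polynomial of degree $D$ on $B$ to vanish on this threefold to $p$-adic precision $j$ therefore costs about $D^2j^2$ digits. We have about $D^4$ coefficients at our disposal, so we can reach $j=D^{2-\epsilon}$ with coefficients of logarithmic height $o(j)$. By the product formula, the polynomial then vanishes to order $D^{2-2\epsilon}$ along the algebraic hyperplane $\ker\omega\subset\Lie B$. Philippon's zero estimate allows only the order $O(D^{4/3})$, and this is a contradiction.

The pattern of auxiliary polynomial and zero estimate is that of W\"ustholz's analytic subgroup theorem \cite{Wu89}, and inequalities of the shape \eqref{ineq} occur in Waldschmidt's theorem \cite{Wa88}. Algebraic formal subgroups were applied to Galois representations by the Chudnovskys and by Bost \cite{Bo01}. Burungale, Skinner and Wan \cite{BSW26} use the $p$-adic analytic subgroup theorem to prove the non-vanishing of eigencomponents of logarithms of rational points. In our setting there are no periods or algebraic points to exploit, and only one place; their role is taken by the subvariety $C$. Theorem~\ref{key} can be read as a statement about Andr\'e's $p$-adic periods \cite{AF22}.

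Section 2 collects the facts that we quote and proves a result on tensor products. Section 3 proves Theorem~\ref{key}. Section 4 deduces the statements about Galois actions.

\bigskip
\begin{center}\textbf{Conventions}\end{center}

We take $\Qb$ to be the algebraic closure of $\Q$ in $\Qb_p$, and write $\End^0$ for $\End\otimes\Q$. Bold letters denote algebraic groups over $\Qb_p$ or $\Qb_\ell$. We denote by $\cO$ the ring of integers of $K_v$, by $\varpi$ a uniformizer, and by $k$ the residue field, of order $q$. A hat denotes $\varpi$-adic completion. For a vector space $M$ with a decreasing filtration, $\deg M:=\sum_i i\dim\gr^iM$, and subspaces carry the induced filtration.

\section{Preliminaries}

\subsection{Crystalline cohomology}\label{s2.1}
We use three standard facts. Let $\cB$ be an abelian scheme over $\cO$ with generic fiber $B$.

\begin{enumerate}[(C1)]
\item For a smooth separated $\cO$-scheme $\cX$ of finite type, $H^1_{\dR}(\widehat\cX/\cO)$ is the crystalline cohomology of $\cX\otimes\cO/p$ relative to $\cO$. It is therefore functorial for morphisms defined modulo $p$ \cite[\S7]{BO78}.
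\item If $\phi\in\End(B_k)$, then $p^n\phi$ lifts uniquely to an endomorphism $\tilde\phi$ of $\cB\otimes\cO/p$ for large $n$. A point of $\cB$ with values in an $\cO/p$-scheme which is zero modulo $\varpi$ is killed by a power of $p$ \cite[\S1.1]{Ka81}.
\item The operator $\phi^*:=p^{-n}\tilde\phi^*$ on $H^1_{\dR}(B/K_v)$ corresponds to the action of $\phi$ on $H^1_{\mathrm{cris}}(B_k)\otimes K_v$ \cite{BO83}. It has the same characteristic polynomial as $\phi$ on $\ell$-adic cohomology. The representation $H^1(B_{\overline K_v},\Q_p)$ is crystalline, and its filtered module is functorially $H^1_{\mathrm{cris}}(B_k)[1/p]$ with the Hodge filtration \cite{Fo82,CI99}.
\end{enumerate}

For a crystalline $\Qb_p$-representation $N$ of $\Gal_{K_v}$, let $D_\tau(N)$ be the $\tau$-component of $D_{\dR}(N)$. It is a filtered $\Qb_p$-vector space of dimension $\dim N$ and degree $\deg_\tau N$, with a linear operator $\Phi$, the $q$-power crystalline Frobenius. The functor $D_\tau$ is exact, strictly compatible with filtrations, and commutes with tensor products and duals. By (C3),
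$$D_\tau(V_p)=H^1_{\dR}(A/K)\otimes_{K,\tau}\Qb_p,\qquad \Phi=\pi^*,$$
where $\pi$ is the Frobenius endomorphism of $A_k$. In particular $\Phi$ is semisimple, with eigenvalues in $\Qb$.

\subsection{Generic and regular places}\label{s2.2}
Since $\bG_p$ is connected, all endomorphisms of $A_{\overline K}$ are defined over $K$. By \cite{Fa83}, $V_p$ is semisimple and its commutant is spanned by $\End(A)$. So each constituent is isomorphic to $\varepsilon^*V_p$ for a primitive idempotent $\varepsilon\in\End(A)\otimes\Qb$.

\begin{lem}\label{generic}
Generic places have density one, and they are regular.
\end{lem}

\begin{proof}
Serre's theorem on Frobenius tori says that $\rank\bG_\ell$ is independent of $\ell$, and that for $v$ in a set of density one, Frobenius generates a Zariski dense subgroup of a maximal torus of $\bG_\ell$ (see \cite[\S1]{LP97}). For $v\nmid\ell$ of good reduction, this last condition is equivalent to $v$ being generic.

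The highest weights of $\bG_\ell$ on $V_\ell$ are minuscule \cite[Corollary~5.11]{Pi98}, so each constituent of $V_\ell$ has all weight multiplicities equal to one. Hence at a generic place Frobenius has distinct eigenvalues on $\varepsilon^*V_\ell$, for every primitive idempotent $\varepsilon$ and every embedding $\Qb\to\Qb_\ell$. By (C3), applied to the traces of the elements $\varepsilon\pi^n$, these are also the eigenvalues of $\Phi$ on $D_\tau(\varepsilon^*V_p)$.
\end{proof}

\subsection{Tensor products}
Let $M$ be a filtered $\Qb_p$-vector space with a semisimple automorphism $\Phi$. We call $M$ \emph{$\Phi$-semistable} if
$$\deg M'\le\frac{\deg M}{\dim M}\cdot\dim M'$$
for every $\Phi$-stable subspace $M'$. The next proposition is an easy case of the tensor product theorems of Faltings--W\"ustholz and Totaro \cite{FW94,To96}. We give a proof by the method of Kempf and Ness \cite{KN79}.

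\begin{prop}\label{tensor}
Let $M_1,\dots,M_s$ be $\Phi$-semistable. Suppose that each has its filtration jumps in $\{0,1\}$ and that $\Phi$ has distinct eigenvalues on each. Then every tensor product of the $M_i$ and their duals is $\Phi$-semistable.
\end{prop}

\begin{proof}
Choose a field isomorphism $\Qb_p\cong\C$. Consider first a single factor $M_i$, with eigenbasis $b_1,\dots,b_n$ and with $\dim\Fil^1=a$. For $x\in\R^n$, give it the Hermitian metric in which the $b_j$ are orthogonal and $\|b_j\|^2=e^{x_j}$. Let $P(x)$ be the orthogonal projector onto $\Fil^1$, and let $(y_I)$ be the Pl\"ucker coordinates of $\Fil^1$. Put
$$h(x):=\log\sum_{|I|=a}|y_I|^2\exp\Big(\sum_{j\in I}x_j\Big)-\frac an\sum_{j=1}^nx_j.$$
The first term is the logarithm of the Gram determinant of a basis of $\Fil^1$, so $\partial h/\partial x_j=P(x)_{jj}-a/n$.

We claim that $h$ is bounded below. Given $x$, renumber the basis so that $x_1\le\dots\le x_n$, and let $d_j:=\dim(\Fil^1\cap\langle b_1,\dots,b_j\rangle)$. By hypothesis $d_j\le aj/n$. If $I$ is the set of $j$ with $d_j>d_{j-1}$, then $y_I\ne0$, and
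$$\sum_{j\in I}x_j=ax_n-\sum_{j<n}(x_{j+1}-x_j)d_j\ge ax_n-\frac an\sum_{j<n}(x_{j+1}-x_j)j=\frac an\sum_jx_j.$$
This proves the claim. A smooth function which is bounded below has points of arbitrarily small gradient. So, given $\epsilon>0$, we can choose the metric so that all diagonal entries of the projector $P_i:=P(x)$ are within $\epsilon$ of $a/n$.

Let $M$ be a tensor product of $t$ factors, with the product metric. Let $Q$ be the sum of the operators $P_i$ acting on the factors $M_i$ and of the operators $-{}^tP_i$ acting on the factors $M_i^\vee$. Then $Q$ is self-adjoint, and $\Fil^rM$ is the sum of its eigenspaces with eigenvalue at least $r$. Let $M'\subset M$ be a subspace with orthogonal projector $\Pi$. Computing in an orthonormal basis of $M'$ adapted to its filtration gives $\deg M'\le\operatorname{tr}(Q\Pi)$.

If $M'$ is $\Phi$-stable, it also has an orthonormal basis of eigenvectors of $\Phi$. An off-diagonal entry of $Q$ changes exactly one factor of a basis tensor, and so changes the eigenvalue of $\Phi$. Hence for a unit eigenvector $y$ only the diagonal entries of $Q$ contribute to $\langle Qy,y\rangle$. They are within $t\epsilon$ of $\deg M/\dim M$. Letting $\epsilon\to0$ finishes the proof.
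\end{proof}

\subsection{Polynomials on abelian varieties}\label{s2.4}
Let $B\subset\mathbb P^r_K$ be an abelian variety of dimension $g$, with coordinates $x_0,\dots,x_r$ such that $x_0$ does not vanish at the origin. Let $Y\subset\Lie B$ be a $K$-subspace with basis $\partial_1,\dots,\partial_w$, viewed as invariant derivations. For a homogeneous polynomial $P$ of degree $D$, put $f_P:=P/x_0^D$. The constants below depend only on the embedded variety $B$ and on the $\partial_i$.

\begin{lem}\label{size}
There are positive integers $d$ and $C_1$ with the following property. If $P$ has integer coefficients of absolute value at most $Z$, and if $m\ge D\ge2$ and $|I|\le m$, then $d^m\,\partial^If_P(0)$ is an algebraic integer of $K$ whose conjugates have absolute value at most $Zm^{C_1m}$.
\end{lem}

\begin{proof}
The $\partial_i$ preserve the ring $K[x_1/x_0,\dots,x_r/x_0]$ of functions on the affine open set $x_0\ne0$. The lemma follows by induction on $|I|$; see \cite[III, \S2]{La66}.
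\end{proof}

The following is Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{Ph86} for the set consisting of the origin.

\begin{thm}\label{zero}
There is a constant $C_2$ with the following property. If $P$ does not vanish identically on $B$ and $\partial^If_P(0)=0$ for all $|I|\le m$, then there is an abelian subvariety $B'\subsetneq B_{\overline K}$ such that
$$m^{\dim(Y+\Lie B')-\dim B'}\le C_2\,D^{\,g-\dim B'}.$$
\end{thm}

\section{Endomorphisms of the reduction}

In \S\ref{s3.1} and \S\ref{s3.2} everything is local. We fix an abelian scheme $\cB/\cO$ of relative dimension $g$ with generic fiber $B$, an ample line bundle $\cL$ on $\cB$, and an endomorphism $\phi$ of $B_k$. Let $C$ be the reduced identity component of $\ker\phi$ and let $c:=\dim C$. Then $\phi^*$ has rank $2(g-c)$. We also fix linearly independent forms
$$\omega_1,\dots,\omega_e\in H^0(B,\Omega^1)\cap\phi^*H^1_{\dR}(B/K_v)$$
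and vectors $\partial_1,\dots,\partial_w\in\Lie B$ on which all the $\omega_i$ vanish. For $b$ large, the series $\exp(p^b\sum z_i\partial_i)$ defines a morphism
$$\gamma_b\colon\Spf\cO\langle z_1,\dots,z_w\rangle\to\widehat\cB.$$

\begin{prop}\label{count}
The integer $\nu:=g-c-e$ is non-negative. There is a constant $C_3$ such that for all large $b$ and all $D,j\ge1$, the subgroup
$$\{s\in H^0(\cB,\cL^D)\mid\gamma_b^*s\equiv0\bmod\varpi^j\}$$
has index at most $\exp(C_3D^cj^{\nu+1})$ in $H^0(\cB,\cL^D)$.
\end{prop}

\subsection{Primitives on the tube}\label{s3.1}
Let $\iota\colon\cT\to\cB$ be the dilatation of $\cB$ along $C$ \cite[\S3.2]{BLR90}. It is a smooth commutative group scheme over $\cO$ with generic fiber $B$. If $\varpi,y_1,\dots,y_{g-c}$ locally generate the ideal of $C$, then $\cT$ is obtained by adjoining the functions $y_i/\varpi$. Thus $\cT_k\to C$ is a bundle of affine spaces. In particular $\cT_k$ is geometrically integral, and it is an extension of $C$ by a unipotent group.

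That unipotent group is killed by some power $p^n$, so multiplication by $p^n$ on $\cT_k$ factors through $C$. Its image is an abelian subvariety
$$C'\subset\cT_k,$$
and $\iota$ restricts to an isogeny $C'\to C$.

\begin{lem}\label{primitive}
After multiplying the $\omega_i$ by a power of $p$, there are global functions $F_1,\dots,F_e$ on $\widehat\cT$ with $dF_i=\iota^*\omega_i$ and $F_i(0)=0$. If $\cO'/\cO$ is a finite unramified extension and $x\in\cT(\cO')$ is a torsion point, then the $F_i$ are invariant under translation by $x$.
\end{lem}

\begin{proof}
Let $\tilde\phi$ be as in (C2). After scaling, $\omega_i=\tilde\phi^*\eta_i$ in $H^1_{\dR}(\cB/\cO)$. The homomorphism $\tilde\phi\circ\iota$, defined modulo $p$, is zero modulo $\varpi$. By (C2), $\tilde\phi\circ\iota\circ[p^n]=0$ for large $n$. By (C1), the form $[p^n]^*\iota^*\omega_i=p^n\iota^*\omega_i$ has trivial class in $H^1_{\dR}(\widehat\cT/\cO)$. A closed $1$-form with trivial class is the differential of a global function. This gives the $F_i$.

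Since $\cT_k$ is geometrically integral, a function on $\widehat\cT_{\cO'}$ is determined by its Taylor series at the origin. So a function with zero differential is constant. The form $dF_i$ is translation invariant, hence $t_x^*F_i=F_i+\kappa$ with $\kappa\in\cO'$. If $x$ has order $n$, then $n\kappa=0$, and so $\kappa=0$.
\end{proof}

\subsection{Counting congruence conditions}\label{s3.2}
We now prove Proposition~\ref{count}. Let $\cJ\subset\cO_{\widehat\cT}$ be the ideal of $C'$; it contains $\varpi$. Let $\cI$ be the $\varpi$-saturation of the ideal $(F_1,\dots,F_e)$. For $0\le a\le i$, define
$$\cK_{i,a}:=\cI+\cJ^{i+1}+\varpi^a\cJ^{i-a},$$
and put $\cK_{i,i+1}:=\cK_{i+1,0}$. These ideals form a decreasing chain with $\cK_{i,0}=\cI+\cJ^i$. The quotients $\cG_{i,a}:=\cK_{i,a}/\cK_{i,a+1}$ are coherent sheaves on $C'$.

\begin{lem}\label{trivial}
Over $\overline k$, each $\cG_{i,a}$ is a trivial vector bundle on $C'$, possibly zero.
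\end{lem}

\begin{proof}
The conormal bundle $\cJ/(\cJ^2,\varpi)$ of the subgroup $C'$ in $\cT_k$ is trivial. Multiplication by $\varpi^a$ induces a surjection
$$\Sym^{i-a}\big(\cJ/(\cJ^2,\varpi)\big)\to\cG_{i,a}.$$
So $\cG:=\cG_{i,a}$ is generated by global sections.

Let $x_0\in C'(\overline k)$ have order $n$ prime to $p$. Since $\cT[n]$ is \'etale over $\cO$, the point $x_0$ lifts to a torsion point $x$ over a finite unramified extension. Translation by $x$ preserves $\cJ$, and it preserves $\cI$ by Lemma~\ref{primitive}. Hence $t_{x_0}^*\cG\cong\cG$.

The points $x_0$ are Zariski dense in $C'$. The locus where $\cG$ is not locally free is a proper closed subset invariant under all of them, so it is empty. The line bundle $\det\cG$ is invariant under a dense set of translations, so it is algebraically trivial. Choose global sections of $\cG$ which form a basis at one point. Their wedge product is a non-zero section of an algebraically trivial line bundle, and so it vanishes nowhere. Thus the sections trivialize $\cG$.
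\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Choose an affine open subset $\Spf\mathcal A$ of $\widehat\cT$ meeting $C'$. Let $(\mathcal R,\mathfrak m)$ be the localization of $\mathcal A$ at the prime ideal of $C'$. It is a Noetherian local ring of dimension $g-c+1$.

The differentials $dF_i$ are linearly independent at every point of the smooth affinoid $\operatorname{Sp}\mathcal A[1/p]$. So the $F_i$ cut out a subspace of pure codimension $e$ there. No minimal prime of $\cI$ contains $\varpi$, and therefore every minimal prime of $\cI$ in $\mathcal A$ has height $e$. It follows that
\begin{equation}\label{dimension}
\dim\mathcal R/\cI\mathcal R\le g-c+1-e=\nu+1.
\end{equation}
The ideal $\cI$ vanishes on the zero section, so $\cG_{0,0}\ne0$. By Lemma~\ref{trivial} its support is all of $C'$. Thus $\mathcal R/\cI\mathcal R$ is non-zero. It has no $\varpi$-torsion, so its dimension is at least one, and $\nu\ge0$.

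The sum of the ranks of the $\cG_{i,a}$ with $i<j$ is the length of $\mathcal R/(\cI\mathcal R+\mathfrak m^j)$. By \eqref{dimension} and the Hilbert--Samuel theorem, this is $O(j^{\nu+1})$. The restriction of $\iota^*\cL$ to $C'$ is ample, so $h^0(C',\iota^*\cL^D)=O(D^c)$. By Lemma~\ref{trivial}, the $\cO$-module
$$H^0\big(\widehat\cT,\ \iota^*\cL^D\otimes\cO_{\widehat\cT}/(\cI+\cJ^j)\big)$$
has length $O(D^cj^{\nu+1})$.

It remains to show that a section $s\in H^0(\cB,\cL^D)$ with trivial image in this module satisfies $\gamma_b^*s\equiv0\bmod\varpi^j$. For $b$ large, the exponential of $\cT$ lifts $\gamma_b$ to a morphism $\gamma'$ with values in $\widehat\cT$ which is zero modulo $\varpi$. Then $\gamma'$ pulls $\cJ$ back into $(\varpi)$. Since $\omega_i(\partial_l)=0$ for all $l$, the function $F_i\circ\gamma'$ has zero differential. It vanishes at $z=0$, so it is zero. As $\cO\langle z\rangle$ has no $\varpi$-torsion, $\gamma'$ pulls $\cI$ back to zero. Hence it pulls $\cI+\cJ^j$ back into $(\varpi^j)$.
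\end{proof}

\subsection{Proof of Theorem~\ref{key}}

\begin{proof}
Put $g:=\dim B$ and $u:=\dim U$. Let $Y\subset\Lie B$ be the annihilator of $U$, with $K$-basis $\partial_1,\dots,\partial_w$, where $w=g-u$. Suppose that $\phi\in\End(B_k)$ violates \eqref{ineq}. Let $\omega_1,\dots,\omega_e$ be a basis of $(U\otimes K_v)\cap\phi^*(H\otimes K_v)$, and define $c$ and $\nu$ as above. The violation says that $e>u(g-c)/g$. With Proposition~\ref{count}, this gives
$$0\le\nu<\frac wg(g-c).$$
In particular $w>0$, and we can choose real numbers $\theta'$ and $\theta$ with
\begin{equation}\label{theta}
\frac gw<\theta'<\theta,\qquad\theta\nu<g-c.
\end{equation}
Let $D$ tend to infinity, and set $m:=\lfloor D^{\theta'}\rfloor$ and $j:=\lfloor D^{\theta}\rfloor$. Note that $m\ge D$. All implied constants below are independent of $D$.

Embed $B$ as in \S\ref{s2.4}. The line bundle $\cO(1)$ extends to an ample line bundle $\cL$ on the abelian scheme $\cB/\cO$, and we may assume that the $x_i$ extend to sections of $\cL$. The line bundle $\gamma_b^*\cL$ is trivial, because it is trivial modulo $\varpi$. In a trivialization, $\gamma_b^*x_0$ is a power series with constant term $\xi\ne0$. We fix $b$ so large that this series is $\xi$ times a unit of $\cO\langle z\rangle$.

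\smallskip\noindent\emph{The auxiliary polynomial.}
There are $\gg D^g$ monomials of degree $D$ which are linearly independent on $B$. Apply the pigeonhole principle and Proposition~\ref{count} to their integer combinations. We obtain a polynomial $P$ of degree $D$, not identically zero on $B$, with $\gamma_b^*P\equiv0\bmod\varpi^j$, whose coefficients are integers of absolute value at most $Z$, where
$$\log Z=O(1+D^{c-g}j^{\nu+1}).$$
By \eqref{theta}, $\log Z=o(j)$.

\smallskip\noindent\emph{Vanishing of derivatives.}
The series $f_P\circ\gamma_b$ lies in $\varpi^j\xi^{-D}\cO\langle z\rangle$. Its coefficient of $z^I$ is $p^{b|I|}\partial^If_P(0)/I!$. Hence for $|I|\le m$,
$$\operatorname{ord}_v\partial^If_P(0)\ge j-O(m).$$
By Lemma~\ref{size}, $d^m\partial^If_P(0)$ is an algebraic integer of $K$. If it is non-zero, the logarithm of its absolute norm is therefore at least $j\log q-O(m)$, and at most $O(\log Z+m\log m)=o(j)$. So for $D$ large, $\partial^If_P(0)=0$ for all $|I|\le m$.

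\smallskip\noindent\emph{The zero estimate.}
Let $B'$ be given by Theorem~\ref{zero} and put $g':=\dim B'<g$. Choose $\psi\in\End(B_{\overline K})$ whose kernel has identity component $B'$. The annihilator of $Y+\Lie B'$ consists of the forms in $U$ which vanish on $\Lie B'$, so it is contained in $U\cap\psi^*H$. By hypothesis its dimension is at most $u(g-g')/g$. Therefore
$$\dim(Y+\Lie B')-g'\ge\frac wg(g-g').$$
Theorem~\ref{zero} now gives $m=O(D^{g/w})$, which contradicts \eqref{theta}.
\end{proof}

\section{Maximality of local Galois actions}

\subsection{Frobenius eigenspaces}
The following result holds at every place of good reduction.

\begin{thm}\label{eigen}
Let $v\mid p$ be a place of good reduction, $W$ a constituent, and $M'\subset D_\tau(W)$ a sum of full eigenspaces of $\Phi$. Then
$$\dim(M'\cap\Fil^1)\le\frac{\deg_\tau W}{\dim W}\cdot\dim M'.$$
\end{thm}

\begin{proof}
Use $\tau$ to view $K$ as a subfield of $\Qb\subset\Qb_p$, and put $H_A:=H^1_{\dR}(A/K)\otimes_K\Qb$. Write $W\cong\varepsilon^*V_p$ as in \S\ref{s2.2}, so that $D_\tau(W)=\varepsilon^*H_A\otimes\Qb_p$. Let $n:=\dim W$ and $a:=\deg_\tau W$. The projector onto $M'$ is induced by an idempotent $\varepsilon'\in\End(A_k)\otimes\Qb$, which is the product of $\varepsilon$ with a polynomial in $\pi$. Choose a number field $F\subset\Qb$, of degree $f$, such that $\varepsilon\in\End^0(A)\otimes F$ and $\varepsilon'\in\End^0(A_k)\otimes F$.

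Consider the abelian variety $A\otimes_\Z\cO_F\cong A^f$. Its first de Rham cohomology over $\Qb$ is a direct sum of copies of $H_A$, indexed by the embeddings $\sigma\colon F\to\Qb$. An element $x\otimes y\in\End^0(A)\otimes F$ acts on the copy $\sigma$ as $\sigma(y)x^*$. The same formula holds over $\Qb_p$ for $x\in\End^0(A_k)$.

Let $B$ be the image of a non-zero integral multiple of $\varepsilon$ on $A\otimes\cO_F$, and let $H:=H^1_{\dR}(B/\Qb)$. Then
$$H=\bigoplus_\sigma\sigma(\varepsilon)^*H_A.$$
Endomorphisms of $A_k$ have rational traces. So the ranks of the idempotents $\sigma(\varepsilon)^*$, which are their traces, are integers conjugate to one another. They are therefore equal, and likewise for $\varepsilon'$. Hence
\begin{equation}\label{ranks}
\dim H=fn,\qquad\dim\varepsilon'^*(H\otimes\Qb_p)=f\dim M'.
\end{equation}
Let $U$ be the $\Fil^1$ of the single summand indexed by the inclusion $F\subset\Qb$. It has dimension $a$ and is stable under $F$.

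We check the hypothesis of Theorem~\ref{key}. The subspaces $\psi^*H$ with $\psi\in\End(B_{\Qb})$ correspond to the rational sub-Hodge structures of $H^1(B_\C,\Q)$. So they are closed under sums and intersections. On them, the function
$$\delta(H'):=\dim(U\cap H')-\frac a{fn}\dim H'$$
satisfies $\delta(H'+H'')+\delta(H'\cap H'')\ge\delta(H')+\delta(H'')$. Hence there is a largest such subspace $H_{\max}$ on which $\delta$ attains its maximum. The group $F^\times$ preserves $U$, and thus $\delta$, so $H_{\max}$ is $F$-stable. By semisimplicity, $H_{\max}$ is the image of an idempotent in the commutant of $F$ in $\End^0(B_{\Qb})$. This commutant is
$$\varepsilon\big(\End^0(A)\otimes F\big)\varepsilon=F,$$
because $\varepsilon$ is primitive over $\Qb$. So $H_{\max}$ is $0$ or $H$. In both cases $\delta(H_{\max})=0$, and the hypothesis holds.

Apply Theorem~\ref{key} over a number field in $\Qb$ over which $U$ is defined, at the place induced by $\Qb\subset\Qb_p$, with $\phi$ a multiple of $\varepsilon'$. The intersection of $U\otimes\Qb_p$ with the image of $\phi^*$ is $M'\cap\Fil^1$. By \eqref{ranks}, its dimension is at most $(a/fn)\cdot f\dim M'$.
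\end{proof}

\begin{remark}
If $\dim W=2$ and $\deg_\tau W=1$, Theorem~\ref{eigen} says that the Hodge line is not $\Phi$-stable unless $\Phi$ is scalar. When $W$ is ordinary at $v$, this is the indecomposability proved in \cite{Hi13,Zh14}.
\end{remark}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $v$ is regular, every $\Phi$-stable subspace of $D_\tau(W)$ is a sum of full eigenspaces. By Theorem~\ref{eigen}, $D_\tau(W)$ is $\Phi$-semistable for every constituent $W$.

The group $\bG_p$ is reductive and acts faithfully on $V_p$. So $N$ is a direct summand of a tensor product $N_0=N\oplus N_1$ of constituents and their duals. By Proposition~\ref{tensor}, $D_\tau(N_0)$ is $\Phi$-semistable. Applying the defining inequality to both summands shows that $N$ has the same average weight as $N_0$. Applying it to $D_\tau(N')$ gives the theorem.
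\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Suppose $N=N'\oplus N''$ under $\Gal_{K_v}$. Theorem~\ref{main}, applied to both summands, gives $\deg_\tau N'\cdot\dim N=\deg_\tau N\cdot\dim N'$. So $\dim N$ divides $\dim N'$, and one summand is zero.

(b) Over $\Qb_p$ the Tate module is $V_p^\vee$. It is a direct sum of irreducible $\Gal_K$-representations $N$ with weights in $\{-1,0\}$. The inertia invariants of such an $N$ form a local subrepresentation of degree zero. If they are non-zero, Theorem~\ref{main} gives $\deg_\tau N\ge0$ for every $\tau$. Then $N$ is crystalline with all weights zero, and so it is unramified at $v$. Thus the inertia invariants are the sum of those $N$ which are unramified at $v$.

If $A$ has no factor of type IV, the Rosati involution is trivial on the center of $\End^0(A)$. A polarization then gives $N^\vee\cong N(-1)$ for each $N$. So $\deg_\tau N=-\frac12\dim N$, and no $N$ is unramified.
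\end{proof}

\subsection{Proof of Theorem~\ref{main2}}
From now on $v$ is generic and ordinary. We first justify \eqref{eq:shape}.

\begin{lem}\label{shape}
There are a maximal torus $\bT$ of $\bG_p$, a cocharacter $\mu$ of $\bT$ with weights $0$ and $-1$ on $V_p$, and a subset $S_v\subset R_v$ such that the following hold.
\begin{enumerate}[(i)]
\item $\bH_v=\bT\ltimes\bU_v$, where $\bU_v:=\prod_{\alpha\in S_v}\bU_\alpha$.
\item If a representation $N'$ of $\bH_v$ has $\bT$-weights $\chi_1,\dots,\chi_n$, then $\deg_\tau N'=-\sum_i\langle\chi_i,\mu\rangle$ for every $\tau$.
\item The image of inertia contains a Zariski dense subgroup of $\bU_v$.
\end{enumerate}
\end{lem}

\begin{proof}
There is an exact sequence $0\to V^0\to V_p\to V^1\to0$ of $\Gal_{K_v}$-representations with $V^0$ unramified and $V^1\cong(V^0)^\vee(-1)$. Geometric Frobenius acts semisimply on $V^0$, and its eigenvalues there are the unit roots $\beta_1,\dots,\beta_g$. Let $\mathbf D$ be the image of $\bH_v$ in $\GL(V^0)\times\GL(V^1)$, and let $\bU_v\subset\Hom(V^1,V^0)$ be the kernel.

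Inertia maps to $\mathbf D$ through the cyclotomic character followed by $\mu(z):=(1,z^{-1})$. So $\mathbf D$ is diagonalizable, and it contains an element with eigenvalues $\beta_i$ on $V^0$ and $q/\beta_i$ on $V^1$. As $v$ is generic, $\dim\mathbf D\ge\rank\bG_p$. Lift $\mathbf D$ to a subgroup of $\bH_v$ by a Levi decomposition. The lift is commutative and contains a maximal torus $\bT$ of the connected reductive group $\bG_p$, so it equals $\bT$.

The vector group $\bU_v$ is normalized by $\bT$, and $\mu$ acts on it with weight $1$. So it is a product of root groups with roots in $R_v$. This proves (i). A character $\chi$ of $\bT$ restricts on inertia to the $\langle\chi,\mu\rangle$-th power of the cyclotomic character, which gives (ii). Finally, the commutator subgroup of the image of $\Gal_{K_v}$ lies in the image of inertia and is Zariski dense in $[\bH_v,\bH_v]=\bU_v$. This gives (iii).
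\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
(a) Let $\lambda$ be a cocharacter of $\bT$ with $\langle\alpha,\lambda\rangle\ge0$ for all $\alpha\in S_v$. Let $\mathfrak g$ be a simple ideal of $\Lie\bG_p$, with root system $\Delta$. It is an irreducible representation of $\bG_p$ of degree zero. For each integer $n$, the sum of the $\lambda$-weight spaces of $\mathfrak g$ of weight at least $n$ is stable under $\bH_v$. By Theorem~\ref{main} and Lemma~\ref{shape}(ii),
$$\sum_{\alpha\in\Delta,\ \langle\alpha,\lambda\rangle\ge n}\langle\alpha,\mu\rangle\ge0.$$
The left side vanishes for $|n|$ large. Sum over $n$ and use that $\langle\alpha,\mu\rangle\in\{-1,0,1\}$. This gives
$$0\le\sum_{\alpha\in\Delta}\langle\alpha,\lambda\rangle\langle\alpha,\mu\rangle=2\sum_{\alpha\in\Delta\cap R_v}\langle\alpha,\lambda\rangle.$$
Since this holds for every such $\lambda$, Farkas' lemma shows that $\sum_{\alpha\in\Delta\cap R_v}\alpha$ is a non-negative combination of the roots in $S_v$. Summing over the simple ideals proves (a). The spans of the root systems of the simple factors are linearly independent, so for each factor we also have
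\begin{equation}\label{cone}
\sum_{\alpha\in\Delta\cap R_v}\alpha=\sum_{\alpha\in\Delta\cap S_v}t_\alpha\,\alpha,\qquad t_\alpha\ge0.
\end{equation}

(b) In a factor of ball type, the roots of $\Delta\cap R_v$ are linearly independent. So each of them occurs on the right of \eqref{cone}. A factor of type $A_1$ or $A_2$ which meets $R_v$ is of ball type.

For the last case, take a simple factor which meets $R_v$ and a constituent $W$ on which it acts non-trivially. Then $\mu$ has two weights on $W$, and by hypothesis one of them has multiplicity one. An irreducible connected reductive subgroup of $\GL(W)$ containing a cocharacter with two weights of coprime multiplicities contains $\SL(W)$ \cite[Proposition~5]{Se67}. So the factor is isogenous to $\SL(W)$ and is of ball type.

(c) Consider a factor of signature $(a,b)$. Regard $\Delta\cap S_v$ as the edge set of a bipartite graph on $\{1,\dots,a\}\sqcup\{a+1,\dots,a+b\}$. The left side of \eqref{cone} is $b\sum_{i\le a}e_i-a\sum_{j>a}e_j$. Take a connected component with $a'$ vertices on the first side and $b'$ on the second. Adding the coordinates of \eqref{cone} over these vertices gives $ba'=ab'$. Since $\gcd(a,b)=1$, the graph is connected. Hence $\bT$ and the groups $\bU_{\pm\alpha}$ with $\alpha\in S_v$ generate $\bG_p$.

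Now let $y$ be a vector fixed by $\bH_v$ in a representation of $\bG_p$. For $\alpha\in S_v$, it is a highest weight vector of weight zero for the $\mathfrak{sl}_2$ attached to $\alpha$. So it is fixed by $\bU_{-\alpha}$ as well, and therefore by $\bG_p$. Apply this to $H^{2i}(A^n_{\overline K},\Qb_p(i))$.

(d) Here $R_v=\{e_i+e_j\mid i\le j\}$, with sum $(g+1)\sum_ie_i$. The map $\gamma\mapsto\gamma-1$ identifies $\bU_v$ with the space of symmetric $g\times g$ matrices supported on $S_v$. Equation \eqref{cone} yields a doubly stochastic matrix supported on $S_v$. By Birkhoff's theorem there is a permutation $s$ with $e_i+e_{s(i)}\in S_v$ for all $i$.

In the determinant of the generic symmetric matrix $(y_{ij})$, the monomial $\prod_iy_{i,s(i)}$ arises only from permutations obtained from $s$ by reversing cycles. These all have the same sign, so the monomial does not cancel. Thus the determinant is not identically zero on $\bU_v$, and Lemma~\ref{shape}(iii) finishes the proof.
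\end{proof}

\subsection{Proof of Theorem~\ref{main3}}\label{s4.4}
We recall what is needed from \cite{An96} and \cite{Za83}. After a finite extension of $K$, there is an abelian variety $A/K$, the Kuga--Satake variety, such that for every $p$ the space $\Lambda\otimes\Q_p$ is a $\Gal_K$-subrepresentation of $\End(H^1(A_{\overline K},\Q_p))$. We also assume that $\Gal_K$ acts trivially on the N\'eron--Severi group and, as always, that $\bG_p$ is connected. The Mumford--Tate conjecture holds for $H^2(X)$. Write
$$\Lambda\otimes\Qb_p=\bigoplus_{\sigma\colon E\to\Qb_p}\Lambda_\sigma.$$
If $E$ is totally real, the image of $\bG_p$ is $\prod_\sigma\SO(\Lambda_\sigma)$, and $\dim\Lambda_\sigma\ge3$. If $E$ is a CM field, then $\Lambda_{\bar\sigma}$ is dual to $\Lambda_\sigma$, and the image of $\bG_p$ is the product of the $\GL(\Lambda_\sigma)$, taken over one $\sigma$ from each conjugate pair.

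The variety $A$ is ordinary at $v$ exactly when $H^2(X)$ is, as one sees from the weights of the spin representation. For K3 surfaces, such places have density one after a finite extension of $K$ \cite{BZ09}.

\begin{proof}[Proof of Theorem~\ref{main3}]
Since $h^{2,0}(X)=1$, the cocharacter $\mu$ has the weights $1$ and $-1$ once each on $\Lambda\otimes\Qb_p$, and all its other weights are zero.

(a) The weight $1$ occurs in a single $\Lambda_\sigma$, and the weight $-1$ occurs in its dual $\Lambda_{\bar\sigma}$. So the roots of $R_v$ which act non-trivially on $\Lambda\otimes\Qb_p$ are those of the factor $\SL(\Lambda_\sigma)$, which has signature $(1,\dim_E\Lambda-1)$. There are $\dim_E\Lambda-1$ of them, and they lie in $S_v$ by Theorem~\ref{main2}(b).

(b) Both non-zero weights occur in the same $\Lambda_\sigma$. In standard coordinates for $\SO(\Lambda_\sigma)$, the roots in $R_v$ are the $e_1\pm e_j$ with $j>1$, together with $e_1$ if $\dim\Lambda_\sigma$ is odd. Their sum is a positive multiple of $e_1$. By \eqref{cone}, summed over the simple factors of $\SO(\Lambda_\sigma)$, the set $S_v$ contains either $e_1$ or both roots $e_1\pm e_j$ for some $j$.

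Let $y\in\Lambda_\sigma$ be a non-zero vector of weight $e_1$. The group $\bU_v$ acts on $\Lambda_\sigma$ by the elements $\exp(y\wedge y')$, where $y'$ runs over the span of the vectors of weight $\alpha-e_1$ for the roots $\alpha\in S_v$ of $\SO(\Lambda_\sigma)$. By the previous paragraph, this span is not totally isotropic. For $y'$ non-isotropic, $(y\wedge y')^2\ne0$. By Lemma~\ref{shape}(iii), some element of inertia lies in $\bU_v$ and has this property. The cyclotomic character is trivial on $\bU_v$, so this element acts on $H^2(X_{\overline K},\Q_p)$ as required.
\end{proof}

\begin{thebibliography}{BSW26}

\bibitem[AF22]{AF22}
Ancona, Giuseppe; Fr\u a\c til\u a, Drago\c s:
Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods, arXiv:2207.09213.

\bibitem[An96]{An96}
Andr\'e, Yves:
On the Shafarevich and Tate conjectures for hyperk\"ahler varieties, \textit{Math. Ann.} \textbf{305} (1996), 205--248.

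\bibitem[BO78]{BO78}
Berthelot, Pierre; Ogus, Arthur:
\textit{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[BO83]{BO83}
Berthelot, Pierre; Ogus, Arthur:
$F$-isocrystals and de Rham cohomology I, \textit{Invent. Math.} \textbf{72} (1983), 159--199.

\bibitem[BZ09]{BZ09}
Bogomolov, Fedor; Zarhin, Yuri:
Ordinary reduction of K3 surfaces, \textit{Cent. Eur. J. Math.} \textbf{7} (2009), 206--213.

\bibitem[BLR90]{BLR90}
Bosch, Siegfried; L\"utkebohmert, Werner; Raynaud, Michel:
\textit{N\'eron models}, Springer, 1990.

\bibitem[Bo01]{Bo01}
Bost, Jean-Beno\^it:
Algebraic leaves of algebraic foliations over number fields, \textit{Publ. Math. IH\'ES} \textbf{93} (2001), 161--221.

\bibitem[BSW26]{BSW26}
Burungale, Ashay; Skinner, Christopher; Wan, Xin:
A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety, arXiv:2603.20886.

\bibitem[CI99]{CI99}
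Coleman, Robert; Iovita, Adrian:
The Frobenius and monodromy operators for curves and abelian varieties, \textit{Duke Math. J.} \textbf{97} (1999), 171--215.

\bibitem[DP26]{DP26}
Deo, Shaunak V.; Palvannan, Bharathwaj:
On local characterizations of Hida families of Siegel modular forms, arXiv:2602.20737.

\bibitem[Fa83]{Fa83}
Faltings, Gerd:
Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \textit{Invent. Math.} \textbf{73} (1983), 349--366.

\bibitem[FW94]{FW94}
Faltings, Gerd; W\"ustholz, Gisbert:
Diophantine approximations on projective spaces, \textit{Invent. Math.} \textbf{116} (1994), 109--138.

\bibitem[Fo82]{Fo82}
Fontaine, Jean-Marc:
Sur certains types de repr\'esentations $p$-adiques du groupe de Galois d'un corps local; construction d'un anneau de Barsotti--Tate, \textit{Ann. of Math.} \textbf{115} (1982), 529--577.

\bibitem[GV04]{GV04}
Ghate, Eknath; Vatsal, Vinayak:
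On the local behaviour of ordinary $\Lambda$-adic representations, \textit{Ann. Inst. Fourier} \textbf{54} (2004), 2143--2162.

\bibitem[GL19]{GL19}
Gregory, Oliver; Liedtke, Christian:
$p$-adic Tate conjectures and abeloid varieties, arXiv:1903.05630.

\bibitem[Hi13]{Hi13}
Hida, Haruzo:
Local indecomposability of Tate modules of non-CM abelian varieties with real multiplication, \textit{J. Amer. Math. Soc.} \textbf{26} (2013), 853--877.

\bibitem[HL20]{HL20}
Hui, Chun Yin; Larsen, Michael:
Maximality of Galois actions for abelian and hyper-K\"ahler varieties, \textit{Duke Math. J.} \textbf{169} (2020), 1163--1207.

\bibitem[Ka81]{Ka81}
Katz, Nicholas:
Serre--Tate local moduli, in \textit{Surfaces alg\'ebriques}, Lecture Notes in Math. \textbf{868}, Springer, 1981, 138--202.

\bibitem[KN79]{KN79}
Kempf, George; Ness, Linda:
The length of vectors in representation spaces, in \textit{Algebraic geometry (Copenhagen, 1978)}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.

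\bibitem[La66]{La66}
Lang, Serge:
\textit{Introduction to transcendental numbers}, Addison-Wesley, 1966.

\bibitem[La95]{La95}
Larsen, Michael:
Maximality of Galois actions for compatible systems, \textit{Duke Math. J.} \textbf{80} (1995), 601--630.

\bibitem[LP97]{LP97}
Larsen, Michael; Pink, Richard:
A connectedness criterion for $\ell$-adic Galois representations, \textit{Israel J. Math.} \textbf{97} (1997), 1--10.

\bibitem[Ph86]{Ph86}
Philippon, Patrice:
Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, \textit{Bull. Soc. Math. France} \textbf{114} (1986), 355--383; errata et addenda, \textbf{115} (1987), 397--398.

\bibitem[Pi98]{Pi98}
Pink, Richard:
$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture, \textit{J. reine angew. Math.} \textbf{495} (1998), 187--237.

\bibitem[Se67]{Se67}
Serre, Jean-Pierre:
Sur les groupes de Galois attach\'es aux groupes $p$-divisibles, in \textit{Proceedings of a conference on local fields (Driebergen, 1966)}, Springer, 1967, 118--131.

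\bibitem[Se68]{Se68}
Serre, Jean-Pierre:
\textit{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[TZ26]{TZ26}
Tang, Zhichao; Zou, Haitao:
Algebraic monodromy groups and the Mumford--Tate conjecture for hyper-K\"ahler varieties, arXiv:2602.19835.

\bibitem[To96]{To96}
Totaro, Burt:
Tensor products in $p$-adic Hodge theory, \textit{Duke Math. J.} \textbf{83} (1996), 79--104.

\bibitem[Wa88]{Wa88}
Waldschmidt, Michel:
On the transcendence method of Gel'fond and Schneider in several variables, in \textit{New advances in transcendence theory}, Cambridge University Press, 1988, 375--398.

\bibitem[Wi02]{Wi02}
Wintenberger, Jean-Pierre:
D\'emonstration d'une conjecture de Lang dans des cas particuliers, \textit{J. reine angew. Math.} \textbf{553} (2002), 1--16.

\bibitem[W\"u89]{Wu89}
W\"ustholz, Gisbert:
Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen, \textit{Ann. of Math.} \textbf{129} (1989), 501--517.

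\bibitem[Za83]{Za83}
Zarhin, Yuri:
Hodge groups of K3 surfaces, \textit{J. reine angew. Math.} \textbf{341} (1983), 193--220.

\bibitem[Zh14]{Zh14}
Zhao, Bin:
Local indecomposability of Hilbert modular Galois representations, \textit{Ann. Inst. Fourier} \textbf{64} (2014), 1521--1560.

\end{thebibliography}
\end{document}
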